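\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{a4wide,amssymb}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\tens}{\otimes}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\act}{\triangleleft}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\sE}{\mathsf{E}}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Rep}{Rep}
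\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\GK}{GKdim}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[Quantum groups with finite dimensional boundary]{Compact quantum groups with finite dimensional boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compact matrix quantum group $\GG$ of polynomial growth is built from its maximal Kac subgroup $\KK$ in two steps: a Drinfeld--Jimbo extension followed by a profinite one. More precisely, there is an intermediate quantum subgroup $\HH$ such that $\HH\backslash\GG$ is an inverse limit of finite quantum spaces, while $\HH$ is obtained by adjoining to $\KK$ the quantized Chevalley generators of a semisimple Lie algebra. The modular operators of $\HH$ obey the Weyl character formula. The same holds for every coamenable compact matrix quantum group for which $\KK\backslash\GG$ has finite Gelfand--Kirillov dimension. Nothing further is assumed about $\KK$, the fusion rules or zero divisors.
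\end{abstract}

\maketitle

\section{Introduction}

Every irreducible representation $U$ of a compact quantum group $\GG$ carries a positive operator $\rho_U$, and $\GG$ is of Kac type when all these operators are trivial. Krajczok and So{\l}tan \cite{KS} proved that this happens if the degrees of the irreducible representations are bounded. They also showed that the spectrum of $\rho_U$ is symmetric under inversion if the degrees occurring in the tensor powers of $U$ grow subexponentially. For the Drinfeld--Jimbo deformations $G_q$ this symmetry is explained by the Weyl character formula. One is led to ask whether a root system lies behind every compact quantum group which is neither of Kac type nor too large.

Each $\GG$ has a largest closed quantum subgroup $\KK$ of Kac type \cite{So,To}, which we call its \emph{Kac part}. For coamenable $\GG$ the quotient $\KK\backslash\GG$ is the Poisson boundary of ergodic random walks on the dual \cite{NY2} and the Furstenberg boundary of the Drinfeld double \cite{HHN}. We say that $\GG$ has \emph{finite dimensional boundary} if it is a coamenable compact matrix quantum group and $\Pol(\KK\backslash\GG)$ has finite Gelfand--Kirillov dimension. This covers all compact matrix quantum groups of polynomial growth, i.e.~those with $\GK\Pol(\GG)<\infty$ (\cite{BV}, \cite[Theorem 4.6]{DPR}).

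Our main result, Theorem \ref{main}, describes such a quantum group relative to its Kac part. There is a canonical subgroup $\KK\subset\HH\subset\GG$ with $\HH\backslash\GG$ profinite, and a Yetter--Drinfeld module $V$ over $\KK$ whose braiding $c$ is governed by a Cartan matrix of finite type. The representations of $\HH$ are exactly the representations $U$ of $\KK$ equipped with an intertwiner $e\colon U\to U\tens V$ satisfying
\begin{equation}\label{DJ}
ee^*-(e^*\tens1)(1\tens c_V)(e\tens1)=c_Uc_U^*-1.
\end{equation}
For $G_q$ the Kac part is the maximal torus, the components of $e$ are the Chevalley generators, and \eqref{DJ} is their usual commutation relation. If the dual of $\GG$ is torsion free, or $\Pol(\GG)$ is a domain, then $\HH=\GG$. We do not classify the Kac part or the profinite step, and we leave open what happens for infinite dimensional boundaries.

The closest earlier results start with some Lie theory in hand. Neshveyev and Yamashita \cite{NY1} classified the non-Kac compact quantum groups with the fusion rules and dimensions of $\mathrm{SU}(n)$. Andruskiewitsch and Schneider \cite{AS1}, building on a theorem of Rosso \cite{Ro} which we also use, characterized quantized enveloping algebras and their variants among pointed Hopf domains of finite Gelfand--Kirillov dimension with abelian coradical and positive braiding. The construction of $\HH$ from $(\KK,V)$ is a compact form of Majid's double bosonization \cite{Ma}. In our setting there is no torus to begin with, and both the generators and the roots have to be produced from amenability.

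For compact quantum groups and $\mathrm{C}^*$-tensor categories we refer to \cite{NT}, and for Yetter--Drinfeld modules and Nichols algebras to \cite{AS2}. Section \ref{notation} fixes the notation. In Section \ref{rank} we define $\HH$ by means of a rank function. Section \ref{cotangent} shows that quotients of $\HH$ by subgroups containing $\KK$ are detected by finite dimensional cotangent spaces, and Section \ref{diag} diagonalizes the braiding of these spaces. Relation \eqref{DJ} and its highest weight theory are the subject of Section \ref{relations}. The main theorem is proved in Section \ref{mainSect}.

\section{Notation}\label{notation}

From now on $\GG$ is a coamenable compact matrix quantum group with Haar state $h$, and $\cA=\Pol(\GG)$. Representations are finite dimensional and unitary. We use one letter for a representation $U=(u_{ij})$ and its Hilbert space, viewed as a right comodule, and write $UU'$ for tensor products. The symbols $\Tr$ and $\tr$ denote the usual and the normalized trace. Limits over $n$ are taken along a fixed free ultrafilter.

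Coamenability means that the fusion matrix of each $U$ has norm $\dim U$, and it passes to closed quantum subgroups. By \cite{HI,Ky} it provides finite sets $\cF_n\subset\Irr\GG$ whose spaces of coefficients $\cA_n$ satisfy
\begin{equation}\label{Folner}
\dim(C\cA_n)/\dim\cA_n\longrightarrow1
\end{equation}
for every finite dimensional subspace $C\subset\cA$ containing $1$.

In an eigenbasis of $\rho_U$ we have $S^2(u_{ij})=\rho_i\rho_j^{-1}u_{ij}$. Let $I$ be the ideal generated by all $S^2(x)-x$. Then $\cK=\cA/I$ is $\Pol(\KK)$. The Woronowicz character vanishes on $I$, so it defines a positive self-intertwiner $\rho$ of every representation of $\KK$, natural and multiplicative under tensor products.

A \emph{coideal} is a unital $*$-subalgebra $B\subset\cA$ with $\Delta(B)\subset B\tens\cA$. A \emph{Hopf module} over $B$ is a left $B$-module with a compatible right coaction of $\cA$. The following is well known (cf.~\cite{DY}).

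\begin{lemma}\label{hopfmod}
Every Hopf module over $B$ is a direct sum of simple ones, each a direct summand of some $B\tens U$. In particular it is projective over $B$. The Hopf module $B$ is simple.
\end{lemma}

\begin{proof}
Every Hopf module is a sum of quotients of modules $B\tens U$. For the inner product given by $h$, the coaction on $B\tens U$ is unitary with finite dimensional isotypic components, and $B$ acts by a $*$-representation. Hence Hopf submodules have orthogonal complements. The endomorphism algebra of $B\tens U$ is finite dimensional, and that of $B$ is $\CC$.
\end{proof}

For a closed quantum subgroup $\LL\supset\KK$ let $I_\LL$ be the kernel of $\res_\LL\colon\cA\to\Pol(\LL)$, and put
\[
B_\LL=\Pol(\LL\backslash\GG)=\{b\mid(\res_\LL\tens\id)\Delta(b)=1\tens b\},\qquad J_\LL=B_\LL\cap\ker\eps,\qquad N_\LL=J_\LL/J_\LL^2.
\]
We call $\LL\backslash\GG$ \emph{profinite} if $B_\LL$ is a directed union of finite dimensional coideals.

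By Tannaka duality $I_\LL$ is spanned by the entries of the matrices $TU-U'T$ with $T\in\Mor_\LL(U,U')$. The entries of $U'^*TU-T$ lie in $J_\LL$, so $I_\LL=\cA J_\LL=J_\LL\cA$. Averaging over $\LL$ gives $B_\LL\cap I_\LL^n=J_\LL^n$. The graded Hopf algebra $\bigoplus I_\LL^n/I_\LL^{n+1}$ is therefore the bosonization over $\Pol(\LL)$ of the braided Hopf algebra $\bigoplus J_\LL^n/J_\LL^{n+1}$. The latter maps onto the Nichols algebra $\mathfrak{B}(N_\LL)$. Here $N_\LL$ is a Yetter--Drinfeld module for the action $b\act x=S(x_{(1)})bx_{(2)}$.

A Yetter--Drinfeld module $Y$ over $\KK$ is the same as a comodule with a half-braiding
\[
c_U\colon YU\to UY,\qquad c_U(y\tens\xi)=\xi_{(0)}\tens y\act\xi_{(1)},
\]
which need not be unitary. Since $S^2=\id$ on $\cK$, partial traces of morphisms of finite dimensional Yetter--Drinfeld modules are again such morphisms. One example is the \emph{twist} $\theta=(\Tr\tens\id)(c_Y)$, for which
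\[
\theta(y)=y_{(0)}\act y_{(1)},\qquad\theta^{-1}(y)=y_{(0)}\act S(y_{(1)}).
\]

\section{Traces and the F{\o}lner rank}\label{rank}

Let $\pi_n(x)\in\End(\cA_n)$ be the compression to $\cA_n\subset L^2(\GG)$ of left multiplication by $x$. By \eqref{Folner}, $\pi_n(xy)-\pi_n(x)\pi_n(y)$ has rank $o(\dim\cA_n)$. Hence $\tau=\lim\tr\circ\pi_n$ is a tracial state on $\cA$.

The bijection $a\tens b\mapsto a_{(1)}\tens a_{(2)}b$ intertwines $x\tens1$ with $\Delta(x)$ and respects the isotypic decomposition of the first leg. It gives invertible elements $\mathsf{W}_n\in\End(\cA_n)\tens\cA$ with
\begin{equation}\label{absorb}
(\pi_n\tens\id)\Delta(x)=\mathsf{W}_n(\pi_n(x)\tens1)\mathsf{W}_n^{-1}.
\end{equation}

\begin{lemma}\label{nilp}
We have $\tau=h_\KK\circ\res_\KK$. The ideal $I$ acts nilpotently on every finite dimensional $\cA$-module.
\end{lemma}

\begin{proof}
The numbers $t_{ij}=\tau(u_{ij}^*u_{ij})$ form a doubly stochastic matrix. With $x_{ij}=\rho_i/\rho_j$, unitarity of the conjugate representation gives $\sum_jx_{ij}t_{ij}=1$. Thus $\sum t_{ij}(x_{ij}-1-\log x_{ij})=0$, so $t_{ij}=0$ unless $\rho_i=\rho_j$. Hence $\tau$ vanishes on $I$ (cf.~\cite{So}).

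By \eqref{absorb} we have $\tau*\phi=\phi(1)\tau$ for every tracial functional $\phi$ on $\cA$, positive or not. Taking $\phi=h_\KK\circ\res_\KK$ proves the first claim. For $b\in J_\KK$ we get $\phi(b)=(\tau*\phi)(b)=\phi(1)\tau(b)=0$. Applied to the character of a module, this shows that $J_\KK$ acts nilpotently. Finally $I^n=\cA J_\KK^n$.
\end{proof}

\begin{lemma}\label{notrace}
Let $\LL\supset\KK$. A $\KK$-invariant tracial functional $\phi$ on $B_\LL$ which vanishes on $J_\LL^3$ vanishes on $J_\LL$.
\end{lemma}

\begin{proof}
Let $\chi\colon B_\LL\to R=B_\LL/J_\LL^3$ be the quotient map. Make $R\tens\cA$ a Hopf module using the action $(\chi\tens\id)\Delta$ and the coaction on the second leg. By Lemma \ref{hopfmod} the morphism $\eps\tens\id\colon R\tens\cA\to\cA$ has a section $\sigma$. The map $s\tens a\mapsto\sigma(a)(s\tens1)$ intertwines $1\tens b$ with $(\chi\tens\id)\Delta(b)$. It is right $R$-linear, preserves isotypic components, and is the identity modulo the nilpotent augmentation ideal of $R$. So $(\chi\tens\pi_n)\Delta(b)$ and $1\tens\pi_n(b)$ are conjugate in $R\tens\End(\cA_n)$.

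Applying $\phi\tens\tr$ yields $(\phi\tens\tau)\Delta(b)=\phi(1)\tau(b)$. By Lemma \ref{nilp} and invariance of $\phi$, this reads $\phi(b)=\phi(1)\eps(b)$.
\end{proof}

Let $\cQ$ be the quotient of $\prod\End(\cA_n)$ by the sequences of rank $o(\dim\cA_n)$. The limit of $\rank/\dim\cA_n$ defines a rank function $\rk$ on matrices over $\cQ$, and square matrices of full rank are invertible. Such F{\o}lner ranks appear in \cite{El}; see \cite{KT} for related constructions on quantum groups. Let $\mathfrak{n}$ be the kernel of the $*$-homomorphism $\cA\to\cQ$ defined by $(\pi_n)$.

\begin{proposition}\label{core}
The ideal $\mathfrak{n}$ defines a closed quantum subgroup $\HH\supset\KK$, and $\HH\backslash\GG$ is profinite. For $x\in M_m(I)$ the matrix $1-x$ is invertible over $\cQ$.
\end{proposition}

\begin{proof}
The last claim holds because $\dim\ker(1-\pi_n(x))\leq\Tr(\pi_n(x)^*\pi_n(x))=o(\dim\cA_n)$ by Lemma \ref{nilp}. For $x\in\mathfrak{n}$ we have $\tau(x^*x)=0$, so $\mathfrak{n}\subset I$.

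We claim that if $z_1,\dots,z_m\in\cQ$ are linearly independent over $\CC$, then for some constant $C$
\begin{equation}\label{rkest}
\max_i\rank y_i\leq C\rk\Bigl(\sum_iy_i\tens z_i\Bigr)
\end{equation}
for complex matrices $y_i$ of any size. The ring $\cQ$ is simple, since the identity matrix is a sum of $l$ terms $axb$ whenever $x$ has relative rank at least $1/l$. So its centre $\Bbbk$ is a field. Write $z_i=\sum_jt_{ij}w_j$ with $t_{ij}\in\Bbbk$ and with the $w_j$ independent over $\Bbbk$. By the density theorem, for each $j$ some map $w\mapsto\sum_sa_swb_s$ sends $w_k$ to $\delta_{jk}$. Hence the rank of $\sum_it_{ij}y_i$ over $\Bbbk$ is bounded as in \eqref{rkest}. A $\CC$-algebra homomorphism $\phi\colon\CC[t_{ij}]\to\CC$ does not increase ranks. By the Nullstellensatz and independence of the $z_i$, the vectors $(\phi(t_{ij}))_i$ span $\CC^m$ as $\phi$ and $j$ vary. This proves \eqref{rkest}.

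For $x\in\mathfrak{n}$ write $\Delta(x)\equiv\sum y_i\tens z_i$ modulo $\cA\tens\mathfrak{n}$, with the $z_i$ independent modulo $\mathfrak{n}$. By \eqref{absorb} and \eqref{rkest}, $\rank\pi_n(y_i)\leq C\rank\pi_n(x)$, so $y_i\in\mathfrak{n}$. Thus $\cA/\mathfrak{n}$ is a $*$-bialgebra.

If $D$ is the image of a finite dimensional subcoalgebra of $\cA$, then $a\tens b\mapsto a_{(1)}\tens a_{(2)}b$ is a surjective endomorphism of the free right module $D\tens\cA/\mathfrak{n}$. It is bijective, because one-sided inverses of square matrices over $\cQ$ are two-sided. So $\cA/\mathfrak{n}$ is a Hopf $*$-algebra (cf.~\cite{Sk}), and it defines $\HH$.

Let $B\subset B_\HH$ be a finitely generated coideal and $J=B\cap\ker\eps$. The left ideal $J$ is generated by finitely many elements of $\mathfrak{n}$, and their kernels in $\cA_n$ have codimension $o(\dim\cA_n)$. So $J$ annihilates a non-zero element of $\cA$. By projectivity it annihilates a non-zero $y\in B$. As in Sweedler's argument for integrals \cite{Sw}, it follows that
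\[
(b\tens1)\Delta(y)=\bigl(1\tens S^{-1}(b_{(2)})\bigr)\Delta(b_{(1)}y)=\bigl(1\tens S^{-1}(b)\bigr)\Delta(y),\qquad b\in B.
\]
Thus the first leg of $\Delta(y)$ spans a non-zero finite dimensional Hopf submodule of $B$. By Lemma \ref{hopfmod} it equals $B$.
\end{proof}

If $\GG$ has finite dimensional boundary then so does $\HH$, and its Kac part is again $\KK$. In Sections \ref{cotangent} and \ref{relations} we replace $\GG$ by $\HH$. Thus we assume there that $\GK B_\KK<\infty$ and that
\begin{equation}\label{reg}
\text{for $x\in M_m(I)$, the matrix $1-x$ annihilates no non-zero row or column over $\cA$.}
\end{equation}

\section{Cotangent spaces}\label{cotangent}

\begin{proposition}\label{finite}
For every closed quantum subgroup $\LL\supset\KK$ the space $N_\LL$ is finite dimensional. It is zero only if $\LL=\GG$.
\end{proposition}

\begin{proof}
Let $B\subset B'$ be finitely generated coideals in $B_\LL$, with augmentation ideals $J,J'\subset I$.

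Suppose first that $B'/JB'$ is infinite dimensional. Choose finite dimensional generating subspaces $1\in C\subset C'$ of $B$ and $B'$. The images of the powers $C'^{\,n}$ in $B'/JB'$ increase strictly, so $C'^{\,n}$ contains elements $x_1,\dots,x_n$ independent modulo $JB'$. By projectivity there are $B$-linear maps $f_j\colon B'\to B$ with $\eps(f_j(x_i))=\delta_{ij}$. By \eqref{reg} the $x_i$ are therefore independent over $B$. Hence $\dim C'^{\,2n}\geq n\dim C^n$ and $\GK B'\geq\GK B+1$.

Fix $B$ with $\GK B>\GK B_\LL-1$. Then $B'/JB'$ is finite dimensional for every $B'$. By \eqref{reg} there are no non-zero idempotent matrices over $J$, so each simple summand of the Hopf module $B'$ contributes to $B'/JB'$. Thus $B'$ is a direct summand of a single $B\tens U$.

We show that $J/J^2\to J'/J'^2$ is onto. This amounts to showing that a derivation $\eta\colon B'\to\CC$ at $\eps$ which vanishes on $B$ is zero. By projectivity $\eta=\eps\circ f$ for a $B$-linear map $f\colon B'\to B$. Since $f$ extends to $B\tens U$, the functional $h\circ f$ is supported on finitely many isotypic components. So $h\circ f=h(\,\cdot\,y)$ for some $y\in B'$. Consequently $f=\Phi(\,\cdot\,y)$, where $\Phi$ is the orthogonal projection onto $B$.

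The modular group acts on $B_\KK$ by right translations, so it preserves $B$. By Takesaki's theorem $\Phi$ is contractive in the operator norm, and $\eps$ is bounded by coamenability. Thus $\eta$ extends to a bounded point derivation of a $\mathrm{C}^*$-algebra, and so it vanishes.

It follows that $N_\LL=\varinjlim J'/J'^2$ is a quotient of the finite dimensional space $J/J^2$. If it is zero, then $J'=J'^2$ for all large $B'$. A column $b$ of generators of the left ideal $J'$ then satisfies $b=xb$ for a matrix $x$ over $J'$. By \eqref{reg} we get $b=0$, so $I_\LL=0$.
\end{proof}

Put $Z_\LL=N_\LL/(N_\LL\act I)$. This is a Yetter--Drinfeld module over $\KK$, and the bosonization formula gives
\begin{equation}\label{conormal}
I_\LL/(II_\LL+I_\LL I)=\cK\tens Z_\LL.
\end{equation}
By Lemma \ref{nilp} and Proposition \ref{finite}, $Z_\LL\neq0$ unless $\LL=\GG$. The involution descends to $Z_\LL$. It inverts the eigenvalues of $\rho$ and satisfies $(z\act x)^*=z^*\act S(x)^*$. We write $W=Z_\KK=N_\KK$.

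\begin{lemma}\label{weights}
The twist of $Z_\LL$ is $\rho$, and $1$ is not an eigenvalue of it. If $I_\LL\subset I^2$, then $\GK\mathfrak{B}(W\oplus Z_\LL)<\infty$.
\end{lemma}

\begin{proof}
For $b\in B_\LL$ we have $\rho b=S^{-2}(b)=b_{(1)}\act S^{-2}(b_{(2)})$. Hence $\theta=\rho$ on $Z_\LL$.

Suppose that $\ker(\rho-1)\neq0$. Let $Y$ be the largest semisimple quotient of this Yetter--Drinfeld summand. It inherits the involution. An invariant inner product gives an invariant bilinear form $g(y,y')=\langle y^*|y'\rangle$ on $Y$. Let $(w_i)$ be a basis of $Y$ with dual basis $(w^i)$ and matrix coefficients $u_{ik}$. Invariance of $g$ gives
\[
g\bigl(c_Y(y\tens y')\bigr)=g(y',\Theta y),\qquad\Theta y=\sum_{i,k}w^k\bigl(y\act S(u_{ik})\bigr)w_i.
\]
The map $\Theta$ is a composition of a braiding with duality morphisms, so it is a natural Yetter--Drinfeld endomorphism. On each simple summand it has the same trace as $\theta^{-1}=1$. Thus $\Theta=1$.

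The $(1,1)$-component of the braided comultiplication maps $J_\LL^2/J_\LL^3$ to $N_\LL\tens N_\LL$ by $bb'\mapsto(1+c)(b\tens b')$. Project to $Y\tens Y$ and apply $g$. We get a $\KK$-invariant functional on $J_\LL^2$ with
\[
\phi(bb')=g(y,y')+g(y',y),
\]
where $y,y'$ are the images of $b,b'\in J_\LL$. Any invariant extension of $\phi$ to $B_\LL$ is tracial and vanishes on $J_\LL^3$. But $\phi(b^*b)>0$ when $y\neq0$, contrary to Lemma \ref{notrace}.

For the last claim, grade $\cA$ by the powers of $I_\LL$, and grade the result by the powers of the kernel of its map onto $\cK$. We obtain a bosonization over $\cK$ of a braided Hopf algebra generated in degree one. By \eqref{conormal} its degree one part is $W\oplus Z_\LL$. Taking $\KK$-invariants is exact, so this algebra is $\gr\gr B_\KK$. Neither passing to an associated graded algebra nor passing to a quotient increases $\GK$.
\end{proof}

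\section{Diagonalization of the braiding}\label{diag}

In this section we split a Yetter--Drinfeld module over $\KK$ into invertible objects of a larger category. The argument adapts the Furstenberg--Zimmer reduction of linear cocycles of amenable groups \cite{Zi}. It also uses a Kempf--Ness choice of inner product \cite{KN} and Day--Dixmier averaging.

Let $\cC$ be a rigid $\mathrm{C}^*$-tensor category with simple unit. A \emph{family} $\eta\colon U\to U'$ is a bounded collection of morphisms $\eta_X\colon UX\to U'X$, natural in $X$. It may be prescribed arbitrarily on simple objects $X$. As in \cite{NY2}, families form a tensor category containing $\cC$, with
\[
(1_R\tens\eta)_X=1_R\tens\eta_X,\qquad(\eta\tens1_R)_X=\eta_{RX}.
\]
If $\cC$ is amenable, with F{\o}lner sets $\cF_n$ \cite{HI,Ky}, put
\[
\sE(\eta)=\lim_n\frac{\sum_{X\in\cF_n}d(X)(\id\tens\Tr_X)(\eta_X)}{\sum_{X\in\cF_n}d(X)^2}.
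\]
This is a positive unital $\cC$-bimodular map with values in $\cC$, and
\begin{equation}\label{mean}
\sE(1_R\tens\eta)=1_R\tens\sE(\eta),\qquad\sE(\eta\tens1_R)=\sE(\eta)\tens1_R.
\end{equation}
Indeed, for finitely supported $\eta$ Frobenius reciprocity gives
\[
\sum_Xd(X)(\id\tens\Tr_X)(\eta_{RX})=\sum_Xd(X)(\id\tens\Tr_X)(\eta_X)\tens1_R.
\]
Applying this to the restriction of $\eta$ to $\cF_n$ gives the second identity up to negligible boundary terms. The first is obvious.

\begin{proposition}\label{split}
Let $Y$ be a finite dimensional semisimple Yetter--Drinfeld module over $\KK$ which is self-conjugate as a representation. For a suitable invariant inner product on $Y$ there is a semisimple $\mathrm{C}^*$-category $\cD\supset\Rep\KK$ with the following properties.
\begin{enumerate}
\item The direct sums of subobjects of the $Y^{\tens n}$ form an amenable rigid $\mathrm{C}^*$-tensor category $\cD_0$ with simple unit, and $\cD$ is a right module category over it. These products extend that of $\Rep\KK$. The trace $\Tr$ extends to a positive multiplicative trace on $\cD$, which is the standard one on $\cD_0$.
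\item The maps $c_U$ are natural for all morphisms of $\cD$.
\item In $\cD_0$ there is an orthogonal decomposition $Y=\bigoplus L_i$, refining a decomposition into simple Yetter--Drinfeld modules, such that $c_U$ restricts to maps $c_U^i\colon L_iU\to UL_i$. The numbers $\|c_F^i\|\,\|(c_F^i)^{-1}\|$ are bounded over simple objects $F$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{The inner product.} Fix a self-conjugate generator $U_0$ of $\cC=\Rep\KK$ and write $c=c_{U_0}$. On each simple summand of $Y$ minimize $\Tr(c^*c)$ over invariant inner products. To see that the minimum is attained, take a minimizing sequence $(1\tens a_n)c(a_n^{-1}\tens1)$ with $a_n$ positive intertwiners of norm one. In the limit $(1\tens a)c=c_\infty(a\tens1)$. So $\ker a$ is a proper Yetter--Drinfeld submodule, hence zero.

Make the summands orthogonal. Differentiation at the minimum gives
\begin{equation}\label{balanced}
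\Tr\bigl((1\tens a)cc^*\bigr)=\Tr\bigl((a\tens1)c^*c\bigr),\qquad a\in\End_\KK(Y).
\end{equation}

\emph{Clusters.} Put $k_X=c_X^*c_X\in\End_\KK(YX)$. We have
\begin{equation}\label{cocycle}
k_{UX}=(c_U\tens1)^*(1\tens k_X)(c_U\tens1),\qquad\|k_R^{-1}\|^{-1}k_X\tens1\leq k_{XR}\leq\|k_R\|\,k_X\tens1.
\end{equation}
Let $X$ be irreducible. Every irreducible summand of $UX$ has dimension at least $\dim X/\dim U$, so $\log k_X$ has at most $(\dim Y)^2$ distinct eigenvalues. List the gaps between consecutive eigenvalues as $g_1(X)\geq g_2(X)\geq\cdots$, completed by zeros. Let $s$ be minimal such that $g_s$ is bounded. If $s=1$ we can take $\cD=\cC$. Assume $s>1$ and put $g=g_{s-1}$.

When $g(X)$ is large, the spectrum of $\log k_X$ consists of $s$ clusters of uniformly bounded diameter, separated by at least $g(X)$. Let $\ell_1(X)<\dots<\ell_s(X)$ be their left ends and $p_{i,X}$ their spectral projections. For the remaining $X$ choose the projections arbitrarily.

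If $X'\subset UXR$ is irreducible, then \eqref{cocycle} and Frobenius reciprocity bound the Hausdorff distance between the spectra of $\log k_X$ and $\log k_{X'}$ in terms of $U$ and $R$. So as $g(X)\to\infty$ we have $g(X')\to\infty$, and $\ell_i(X')-\ell_i(X)$ stays bounded.

Call a family $\eta$ \emph{invariant} if $\|\eta_{XR}-\eta_X\tens1\|\to0$ as $g(X)\to\infty$, for every $R$. Invariant families form a tensor $*$-category containing $\cC$. By \eqref{cocycle} and operator monotonicity, $\log k_{XR}-\log k_X\tens1$ is bounded in $X$. Since the gaps tend to infinity, the families $p_i$ are invariant.

Choose $X_n$ with $g(X_n)\to\infty$. For a family $\eta$ put $\eta'_X=\lim_n(\id\tens\tr_{X_n})(\eta_{XX_n})$ and $\sE'(\eta)=\sE(\eta')$. Then $\sE'$ also satisfies \eqref{mean}. Let $\mathsf{m}$ be its restriction to $\ell^\infty(\Irr\KK)$. We obtain a trace on families,
\[
t(\eta)=\Tr\sE'(\eta)=\mathsf{m}\bigl(X\mapsto(\Tr\tens\tr_X)(\eta_X)\bigr).
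\]
Call $\eta\colon U\to U'$ \emph{null} if $t(\eta^*\eta)=0$. The bound on dimensions of summands gives
\begin{equation}\label{norms}
\|\eta_X\|^2\leq\dim U\cdot(\Tr\tens\tr_X)(\eta_X^*\eta_X),
\end{equation}
so this means $\mathsf{m}(\|\eta_X\|^2)=0$. Null families form a tensor $*$-ideal. It contains every family which tends to zero as $g(X)\to\infty$.

\emph{Splitting.} Let $p=p_1+\dots+p_i$. By \eqref{cocycle} the family $(1\tens(1-p))c(p\tens1)$ tends to zero as $g(X)\to\infty$. Hence $\eta=(1\tens p)c((1-p)\tens1)$ satisfies
\[
t(\eta^*\eta)=t\bigl((1\tens p)cc^*\bigr)-t\bigl((p\tens1)c^*c\bigr)=0,
\]
by \eqref{mean} and by \eqref{balanced} with $a=\sE'(p)$. As $U_0$ generates $\cC$, we get for all $U$
\begin{equation}\label{commute}
c_U(p_i\tens1)=(1\tens p_i)c_U\qquad\text{modulo null families.}
\end{equation}

\emph{Naturality.} Let $\eta\colon U\to U'$ be invariant and put $\vartheta=c_{U'}(1_Y\tens\eta)-(\eta\tens1_Y)c_U$. Naturality of $c$ and $\eta$ in $\cC$ gives
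\[
(1\tens c_X)\vartheta_X=(\eta_X\tens1-\eta_{XY})c_{UX}.
\]
So $(1\tens k_X)^{1/2}\vartheta_Xk_{UX}^{-1/2}\to0$ as $g(X)\to\infty$. On their $i$-th clusters $k_X$ and $k_{UX}$ are both comparable to $\exp\ell_i(X)$. Hence $(1\tens p_i)\vartheta(p_i\tens1)$ is null. The off-diagonal blocks are null by \eqref{commute}. Thus $\vartheta$ is null.

\emph{The category.} Fix an ultrafilter $\omega$ on $\Irr\KK$ in the support of $\mathsf{m}$. Null families vanish at $\omega$. Let $\cD$ be the category of invariant families modulo those vanishing at $\omega$, completed under subobjects. Its morphism spaces are finite dimensional, because $\dim\Mor(UX,U'X)$ is bounded in $X$.

Vanishing at $\omega$ is clearly preserved by tensoring with identities on the left. It is also preserved by $\eta\mapsto\eta\tens1_Y$. This follows from \eqref{norms}, since $f=\Tr_U(\eta^*\eta)$ is an invariant scalar family and $f\tens1_Y-1_Y\tens f$ is null by naturality. So the products in (1) are well defined, and $\eta\mapsto\lim_\omega\Tr_U(\eta)$ is a multiplicative trace.

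The intrinsic dimension of $Y$ in $\cD_0$ is at most $\dim Y$. The norm of its fusion matrix in $\cD_0$ is at least its norm in $\cC$, which is $\dim Y$. Hence these numbers coincide. So $\cD_0$ is amenable and the trace is standard.

\emph{Distortion.} Let $b=c_U(p_i\tens1)$. Let $\sigma\colon U\to U$ be the family acting on a summand $X'\subset UX$ by $\exp(\ell_i(X')-\ell_i(X))$. Apply \eqref{cocycle} to the $i$-th diagonal blocks of $c_U$ and $c_U^{-1}$, and use \eqref{commute}. At $\omega$ we obtain
\[
C^{-1}p_i\tens\sigma\leq b^*b\leq C\,p_i\tens\sigma,
\]
where $C$ depends only on the diameters of the clusters. The partial trace of $p_i\tens\sigma$ over $Y$ lies between $\sigma/\dim Y$ and $\sigma\dim Y$. After enlarging $C$ we may therefore replace $\sigma$ by $(\Tr_Y\tens\id)(b^*b)$. This is a morphism of $\cD$, so it compresses to a scalar on each simple subobject of $U$. Cutting the $p_i$ by the simple summands of $Y$ gives (3).
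\end{proof}

We will use Rosso's theorem (\cite[Theorem 21]{Ro}, with a proof in \cite[Section 2]{AS1}). It says that if a diagonal braiding $(q_{ij})$ has all $q_{ii}$ positive and different from $1$, and its Nichols algebra has finite Gelfand--Kirillov dimension, then $q_{ij}q_{ji}=q_{ii}^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type.

\begin{theorem}\label{cartan}
In Proposition \ref{split} assume in addition that the eigenvalues of the twist are positive and different from $1$, and that $\GK\mathfrak{B}(Y)<\infty$. Let $\theta_i$ be the value of the twist on $L_i$. Then the $L_i$ are invertible, and the components $c_{ij}\colon L_iL_j\to L_jL_i$ of the braiding satisfy
\[
c_{ii}=\theta_i,\qquad c_{ji}c_{ij}=\theta_i^{a_{ij}}
\]
for a Cartan matrix $(a_{ij})$ of finite type.
\end{theorem}

\begin{proof}
Fix $i$ and use the map $\sE$ of the category $\cD_0$. Let $\varphi$ be the natural endomorphism equal to $\log\|c_F^i\|$ on a simple object $F$. By Proposition \ref{split}(3), $\varphi_{UX}-\varphi_U\tens1-1\tens\varphi_X$ is bounded uniformly in $U$ and $X$. Put
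\[
\kappa_U=\exp\sE\bigl((\varphi_{UX}-1\tens\varphi_X)_X\bigr).
\]
By \eqref{mean}, $\kappa$ is a positive natural monoidal automorphism, and $\log\kappa-\varphi$ is uniformly bounded. So $c'_U=c_U^i(1\tens\kappa_U^{-1})$ is a half-braiding which is uniformly bounded together with its inverse.

The positive invertible morphism $a=\sE((c_X'^*c'_X)_X)\in\End(L_i)$ satisfies $a\tens1=c_U'^*(1\tens a)c'_U$ by \eqref{mean}. Conjugation by $a^{1/2}$ therefore makes $c'$ unitary. The twist of a unitary braiding is unitary \cite{Mu}, so $\kappa_{L_i}=\theta_i$. Thus, after conjugation by $(a^{1/2})^{\tens n}$, each braid generator acts on $L_i^{\tens n}$ as $\theta_i$ times a unitary.

It follows that all quantum symmetrizers of $L_i$ are invertible. Otherwise their kernel in the lowest possible degree $n\geq2$ would be primitive in the braided tensor algebra, and the antipode would act on it by $-1$ (cf.~\cite{Fa}). But the antipode in degree $n$ is $(-1)^n$ times the half twist, whose eigenvalues have modulus $\theta_i^{n(n-1)/2}\neq1$. Hence $d(L_i)^n\leq\dim\mathfrak{B}^n(Y)$ for all $n$, and so $d(L_i)=1$.

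Now $c_{ii}=\theta_i$, and each $c_{ji}c_{ij}$ is a scalar. Put $q_{ii}=\theta_i$, and for $i>j$ put $q_{ij}=1$ and $q_{ji}=c_{ij}c_{ji}$. The maps $q_{ij}^{-1}c_{ij}$ satisfy the relations of the symmetric groups and are trivial for $i=j$. They identify all tensor words in the $L_i$ of a given multidegree. Under these identifications the symmetrizers of $Y$ become those of the diagonal braiding $(q_{ij})$. So the two Nichols algebras have the same Hilbert series, and Rosso's theorem applies.
\end{proof}

\section{The Drinfeld--Jimbo relations}\label{relations}

By Lemma \ref{weights} we have $W=V\oplus\overline{V}$, where $V$ is the part on which $\rho<1$ and $\overline{V}$ is its image under the involution. In particular $S^2$ has no non-zero fixed vectors in $I/I^2$, so its fixed subalgebra in $\cA/I^2$ is a copy of $\cK$. Modulo $I^2$, each representation of $\GG$ can therefore be written as $U=U|_\KK(1+\tilde e_U)$.

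Applying $\Delta$ shows that $\tilde e_U$ has entries in $W$ and is a $\KK$-intertwiner $U\to UW$. As $U$ varies, these entries span $W$. Unitarity gives $\tilde e_U^*=-\tilde e_U$ in $\mathrm{B}(U)\tens W$, so $\tilde e_U$ is determined by its component $e_U\colon U\to UV$. Multiplying two representations gives
\begin{equation}\label{coproduct}
e_{UU'}=(1\tens c_{U'})(e_U\tens1)+1\tens e_{U'}.
\end{equation}
By Tannaka duality there is a closed quantum subgroup $\LL\supset\KK$ whose intertwiners are the $\KK$-intertwiners commuting with $e$ and $e^*$. These are intertwiners modulo $I^2$, so $I_\LL\subset I^2$. We will see in Section \ref{mainSect} that $\LL=\GG$. For now write $Z_\LL=Z\oplus\overline{Z}$, with $\rho<1$ on $Z$.

\subsection*{The root system}

Let $Y$ be the semisimplification of $W\oplus Z_\LL$. Semisimplification does not increase the ranks of the symmetrizers, so Theorem \ref{cartan} applies to $Y$ by Lemma \ref{weights}. Let $L_1,\dots,L_r$ be the summands coming from $V$, and $L_{r+1},\dots,L_m$ those coming from $Z$. For $i\leq m$ write $\theta_i=q_i^2$ with $0<q_i<1$.

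If $\theta_i<1<\theta_j$, then $\theta_i^{a_{ij}}=\theta_j^{a_{ji}}$ forces $a_{ij}=0$. So $Y_-=L_1\oplus\dots\oplus L_m$ has trivial double braiding with its conjugate $\overline{Y_-}$. Take any invariant inner product on $Y_-$. The formula $(z\act x)^*=z^*\act S(x)^*$ says that $\overline{Y_-}$ is dual to $Y_-$ with the half-braiding $(c_U^*)^{-1}$. Triviality of the double braiding passes to duals. Hence the braiding of $Y_-$ is self-adjoint, and
\begin{equation}\label{cartantype}
c_{ij}=q_i^{a_{ij}}s_{ij},\qquad s_{ji}=s_{ij}^*=s_{ij}^{-1},\qquad s_{ii}=1,\qquad i,j\leq m.
\end{equation}

For finite dimensional Yetter--Drinfeld modules $X$ and $N$, take the Riesz idempotent of the double braiding on $XN$ for the open unit disc. Let $\nu^X_N$ be its partial trace over $X$. This is a Yetter--Drinfeld endomorphism of $N$, natural in $N$. If $X$ is a simple summand of $Y_-$, then by \eqref{cartantype} $\nu^X_{Y_-}$ is the projection onto $X$. The generalized eigenspaces of the maps $\nu^X_V$ therefore split $V$ into simple modules. So $V=L_1\oplus\dots\oplus L_r$.

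From now on $c_U$ denotes the half-braiding of $V$. Let $p_i$ be the projection onto $L_i$. Define positive natural endomorphisms $K_1,\dots,K_r$ of the objects of $\cD$ by
\begin{equation}\label{K}
c_Uc_U^*=\sum_{i\leq r}K_i(U)^2\tens p_i,\qquad\text{so that}\qquad K_i(UL_j)=q_i^{a_{ij}}K_i(U)\tens1,\quad j\leq m.
\end{equation}
In particular $L_1,\dots,L_r$ are pairwise non-isomorphic, so they are orthogonal for every invariant inner product on $V$.

Let $\mathfrak{g}$ be the semisimple Lie algebra with Cartan matrix $(a_{ij})_{i,j\leq r}$ and simple roots $\alpha_i$. Normalize its invariant form by $(\alpha_i,\alpha_j)=-a_{ij}\log q_i$, and let $\delta$ be half the sum of the positive roots.

For $\mu=\sum\mu_i\alpha_i$ in the root lattice put $L_\mu=L_1^{\mu_1}\cdots L_r^{\mu_r}$. The unitaries $s_{ij}$ give coherent identifications $L_iL_\mu=L_{\mu+\alpha_i}$. For a simple object $F$ of $\cD$ put
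\[
\cH_F(U)=\bigoplus_\mu\Mor_\cD(F,UL_\mu).
\]
This Hilbert space is finite dimensional, since by \eqref{K} the objects $FL_{-\mu}$ are pairwise non-isomorphic. Given an intertwiner $e\colon U\to UV$, composition with its components $U\to UL_i$ defines nilpotent operators $E_i$ on $\cH_F(U)$. Naturality of $K_i$ gives $K_iE_jK_i^{-1}=q_i^{-a_{ij}}E_j$.

\begin{proposition}\label{relation}
For a suitable invariant inner product on $V$, every $e_U$ satisfies \eqref{DJ}. Solutions of \eqref{DJ} are closed under the tensor product \eqref{coproduct}.
\end{proposition}

\begin{proof}
Let $\gamma_U\in\End_\KK(UV)$ be the left hand side of \eqref{DJ}. We claim that
\begin{equation}\label{gamma}
\gamma_{UU'}=(1\tens c_{U'})(\gamma_U\tens1)(1\tens c_{U'})^*+1\tens\gamma_{U'}.
\end{equation}
Write \eqref{coproduct} as $a+b$. The terms quadratic in $b$ give $1\tens\gamma_{U'}$. Those quadratic in $a$ give the first summand, by naturality of $c$ with respect to $c_{U'}^*$. Naturality with respect to $e_{U'}^*$ gives
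\[
(b^*\tens1)(1\tens c_V)(a\tens1)=(1\tens c_{U'})(e_U\tens e_{U'}^*)=ab^*,
\]
so this pair of mixed terms cancels. The other pair is its adjoint, because $c_V=c_V^*$. This proves \eqref{gamma}. The right hand side of \eqref{DJ} satisfies the same identity, which gives the second claim.

By Frobenius reciprocity, $\gamma$ defines a linear map $\partial\colon\cA\to V\overline{V}$ which is equivariant for the adjoint coaction of $\KK$. By \eqref{gamma}, $\partial(xy)=\partial(x)\act y+\eps(x)\partial(y)$. Its restriction to $J_\KK$ induces a Yetter--Drinfeld morphism $W\to V\overline{V}$.

Define $\overline\nu$ in the same way as $\nu^V$, but with $\overline{V}$ and the exterior of the closed unit disc. By Theorem \ref{cartan}, the natural endomorphism $\nu^V\overline\nu$ equals $1$ on $V\overline{V}$ and $0$ on $W$ and on $\CC$. So the morphism $W\to V\overline{V}$ is zero, and $\partial$ factors through $\cK$. There it defines an extension of the Yetter--Drinfeld module $\CC$ by $V\overline{V}$, which $\nu^V\overline\nu$ splits. Hence
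\[
\gamma_U=c_U(f\tens1)c_U^*-1\tens f
\]
for some $f\in\End_\KK(V)$. We may take $f=\sum f_ip_i$ self-adjoint.

It remains to show that $f$ is positive and invertible. The morphism $c_U(f\tens1)c_U^*$ commutes with all $K_j(U)\tens1$ and $K_j(UV)$. So it has the form $\sum M_i\tens p_i$. On $\cH_F(U)$ we obtain
\[
E_iE_i^*-q_i^2E_i^*E_i=M_i-f_i,\qquad M_iE_i=q_i^{-4}E_iM_i.
\]
The entries of the $e_U$ span $V$, so $E_i\neq0$ for some $U$ and $F$. Take an eigenvector $\xi$ of $M_i$ in $\ker E_i\cap\operatorname{ran}E_i$, with eigenvalue $x$. Let $n\geq1$ be maximal with $E_i^{*n}\xi\neq0$. Evaluating the first relation on $\xi$ and on $E_i^{*n}\xi$ gives $x>f_i\geq q_i^{4n}x$. Hence $x>0$ and $f_i>0$. Changing the inner product on $V$ by $f^{-1}$ turns $f$ into $1$.
\end{proof}

\subsection*{Highest weights}

Fix this inner product and use it in \eqref{K}. Let $\cE(\KK,V)$ be the $\mathrm{C}^*$-tensor category of all pairs $(U,e)$, where $U\in\Rep\KK$ and $e\in\Mor_\KK(U,UV)$ satisfies \eqref{DJ}. Its morphisms are the intertwiners commuting with $e$ and $e^*$, and its tensor product is \eqref{coproduct}. It contains $\Rep\LL$ as a full subcategory.

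For a pair $(U,e)$, relation \eqref{DJ} gives on each $\cH_F(U)$
\[
[E_i,E_j^*K_j^{-1}]=\delta_{ij}(K_i-K_i^{-1}).
\]
These are the Drinfeld--Jimbo relations with parameters $q_i^{-1}$. The Serre relations are automatic in irreducible highest weight modules. So $\cH_F(U)$ is a direct sum of finite dimensional irreducible $U_q(\mathfrak{g})$-modules, with $K_i$ acting by $\exp(\alpha_i,\mu)$ in weight $\mu$. Their characters are given by the Weyl formula (\cite{Ja}, \cite[Section 2.4]{NT}).

Let $\Sigma$ be the group of permutations of the simple roots which preserve the form.

\begin{lemma}\label{descent}
If $\phi$ is a $\Sigma$-invariant function of $r$ variables, then $\phi(K_1,\dots,K_r)\in\End_\KK(U)$ for every $U\in\Rep\KK$.
\end{lemma}

\begin{proof}
Conjugate $c_Uc_U^*$, $|c_V|$ and $\rho_V$ by the permutation operators built from the unitary part of $c_V$. This gives commuting $\KK$-endomorphisms of $UV^{\tens r}$ which act on $UL_{i_1}\cdots L_{i_r}$ by $K_{i_k}^2$, by $\exp(-(\alpha_{i_k},\alpha_{i_l}))$ and by $q_{i_k}^2$. By functional calculus, cut down to the tuples $(i_1,\dots,i_r)$ belonging to $\Sigma$ and apply $\phi$. The partial trace of the result over $V^{\tens r}$ is $|\Sigma|\,\phi(K_1,\dots,K_r)$.
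\end{proof}

Write $2\delta=\sum n_i\alpha_i$ and put $\varrho=\prod K_i^{n_i}$. By Lemma \ref{descent} this is a natural automorphism on $\Rep\KK$. By \eqref{K},
\begin{equation}\label{varrho}
\varrho_{UV}=\varrho_U\tens\rho_V,\qquad\varrho_Z\geq1.
\end{equation}

\begin{proposition}\label{highest}
Let $(U,e)$ be irreducible in $\cE(\KK,V)$. Then $T=\ker e$ is an irreducible representation of $\KK$ and determines $(U,e)$ up to equivalence. It is the eigenspace of $\varrho_U$ for the largest eigenvalue. The weights occurring in $T$ belong to the $\Sigma$-orbit of one dominant integral weight $\lambda$, and
\begin{equation}\label{Weyl}
\Tr\varrho_U^t=\dim T\prod_{\beta>0}\frac{\sinh t(\lambda+\delta,\beta)}{\sinh t(\delta,\beta)},\qquad t\in\mathbb{R}\setminus\{0\}.
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{varrho}, $e$ raises and $e^*$ lowers the eigenvalues of $\varrho_U$. So $T\neq0$. Given a non-zero subrepresentation $T_0\subset T$, put $T_{n+1}=e^*(T_nV)$. By \eqref{DJ} and induction, $eT_{n+1}\subset T_nV$. Hence $\sum T_n=U$. Since $T$ is orthogonal to the range of $e^*$, we get $T=T_0$. This also identifies $T$ as the top eigenspace.

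If two irreducible pairs have equivalent kernels, apply the same construction to the diagonal copy of $T$ in their direct sum. It generates a proper subobject projecting onto both, so the pairs are equivalent.

By Lemma \ref{descent} every $\Sigma$-invariant function of the $K_i$ is scalar on $T$. This gives the statement on $\lambda$. Finally,
\[
\Tr\varrho_U^t=\sum_F\Tr(1_F)\Tr\bigl(\varrho^t|\cH_F(U)\bigr),\qquad\dim T=\sum_F\Tr(1_F)\dim\cH_F(T),
\]
where $F$ runs through the simple objects modulo the root lattice. As $\cH_F(T)$ is the space of highest weight vectors of $\cH_F(U)$, the Weyl formula yields \eqref{Weyl}.
\end{proof}

\section{Structure of quantum groups with finite dimensional boundary}\label{mainSect}

\begin{theorem}\label{main}
Let $\GG$ be a coamenable compact matrix quantum group with Kac part $\KK$, and assume that $\GK\Pol(\KK\backslash\GG)<\infty$. Then $\bigcap_nI^n$ defines a closed quantum subgroup $\HH\supset\KK$ with the following properties.
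\begin{enumerate}
\item The quantum space $\HH\backslash\GG$ is profinite.
\item There is a finite dimensional Yetter--Drinfeld module $V$ over $\KK$, with an invariant inner product, such that
\[
\Rep\HH=\cE(\KK,V)
\]
as tensor categories of Hilbert spaces. In a $\mathrm{C}^*$-tensor category extending the one generated by $V$, this module is a sum of $\dim V$ invertible objects, with braiding \eqref{cartantype} for the Cartan matrix of a semisimple Lie algebra $\mathfrak{g}$.
\item An irreducible representation $U$ of $\HH$ is determined by the top eigenspace $T$ of its modular operator $\rho^\HH_U$. This eigenspace is an irreducible representation of $\KK$, and $\Tr(\rho_U^\HH)^t$ is given by the right hand side of \eqref{Weyl} for a dominant integral weight $\lambda$ of $\mathfrak{g}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\HH$ be as in Proposition \ref{core}, so that (1) holds. Finite dimensional coideals are $\mathrm{C}^*$-algebras. Hence $\mathfrak{n}=\cA J_\HH$ is generated by idempotents of $I$, and $\mathfrak{n}\subset\bigcap I^n$. Replace $\GG$ by $\HH$ and use the notation of Section \ref{relations}.

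\emph{Step 1: $\LL=\GG$.} Let $\rho^\LL$ be the Woronowicz character of $\LL$, viewed on $\KK$. Both $\rho$ and $\rho^\LL$ implement $S^2$ on $\Pol(\LL)$. So the character $\zeta=\rho(\rho^\LL)^{-1}$ is scalar on each irreducible representation $U$ of $\LL$. By \eqref{varrho}, $\varrho^{-1}\rho$ commutes with $e$ and $e^*$, so it is scalar on $U$ too. Formula \eqref{Weyl} gives $\Tr\varrho_U=\Tr\varrho_U^{-1}$, whence $\rho^\LL_U=\varrho_U$. By naturality $\rho^\LL=\varrho$ on all representations of $\KK$.

Suppose that $\LL\neq\GG$, so $Z\neq0$. Then $\zeta<1$ on $Z$ by \eqref{varrho}. The automorphism
\[
x\longmapsto\zeta^{-1}(x_{(1)})\,x_{(2)}\,\zeta(x_{(3)})
\]
of $\cA$ is diagonalizable and preserves $I$. It is trivial modulo $I_\LL$ and acts on $J_\LL$ as $\zeta$. Choose an eigenvector $b\in J_\LL$ with eigenvalue different from $1$ and non-zero image in $Z_\LL$. Since $b\in I^2$, it is a sum of products $xy$ of eigenvectors in $I$, each product having the same eigenvalue as $b$. In each product one factor has eigenvalue different from $1$ and so lies in $I_\LL$. Thus $b\in II_\LL+I_\LL I$, contradicting \eqref{conormal}.

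So $\LL=\GG$ and $\rho=\varrho$, and Proposition \ref{highest} gives (3). By the double commutant theorem, convolution products of functionals on $\cA/I^2$ now separate the points of $\cA$. A product of $n$ of them vanishes on $I^{n+1}$, so $\bigcap I^n=0$. For the original quantum group this means $\mathfrak{n}=\bigcap I^n$.

\emph{Step 2: regular highest weights occur.} Call a non-zero representation of $\KK$ a \emph{top} if it embeds in $\ker e_U$ for some $U\in\Rep\GG$. Tensor products of tops are tops. For a top $T$ put $Q_T=c_Tc_T^*-1$. By \eqref{DJ} this is the restriction of $ee^*$ to $TV$, so $Q_T\geq0$. Moreover
\begin{equation}\label{Q}
Q_{T'T}=1\tens Q_T+(1\tens c_T)(Q_{T'}\tens1)(1\tens c_T)^*.
\end{equation}
Let $V_0\subset V$ be the common kernel of the operators $(\Tr\tens\id)(Q_T)$. It is the sum of those $L_i$ for which $K_i=1$ on all tops.

By Lemma \ref{descent}, $\rank Q_T/\dim T$ is an integer for irreducible $T$. Choose a top $T\subset\ker e_U$ maximizing this ratio. Then \eqref{Q} forces $\ker Q_{T'T}=T'\tens\ker Q_T$ for every top $T'$. Hence $c_T^*\ker Q_T\subset V_0T$. Comparing dimensions gives $\ker Q_T=TV_0$.

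The subspaces $T\tens e^*(TV)$ and $e^*(TV)\tens T$ of $UU$ are orthogonal, and each has the dimension of $TTV_0^\perp$. The map $e_{UU}$ sends each of them injectively into $TTV$. Its range is orthogonal to $TTV_0$, because $Q_{TT}$ vanishes there. So the kernel of $e_{UU}$ on their sum is equivalent to $TTV_0^\perp$, which is thus a top or zero.

By \eqref{K} it follows that $a_{ij}=0$ whenever $L_i\subset V_0$ and $L_j\subset V_0^\perp$. So $V_0$ corresponds to a union of components of the Dynkin diagram on which all highest weights vanish. The corresponding $E_i$ are then zero in every representation. As the entries of the $e_U$ span $V$, we get $V_0=0$, and $Q_T$ is invertible. Taking irreducible summands of $T^{\tens n}$, we obtain irreducible $U_n\in\Rep\GG$ with $T_n=\ker e_{U_n}$ such that the least eigenvalue of $Q_{T_n}$ tends to infinity.

\emph{Step 3: every pair occurs.} Let $X\in\cE(\KK,V)$. We claim that $\ker e_{XU_n}$ is equivalent to $XT_n$ for large $n$. Decompose a vector of this kernel according to the eigenspaces of $\rho$ on $U_n$. By \eqref{coproduct} its highest component is killed by $1\tens e_{U_n}$. So the projection $\ker e_{XU_n}\to XT_n$ is injective.

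Consequently all coordinates of all highest weights of $XU_n$ tend to infinity. For an irreducible pair, \eqref{Weyl} at $t=1$ reads
\begin{equation}\label{ratio}
\frac{\Tr\rho_U}{\Tr(\rho|\ker e_U)}=\prod_{\beta>0}\frac{1-\exp(-2(\lambda+\delta,\beta))}{1-\exp(-2(\delta,\beta))}.
\end{equation}
Apply this to $U_n$ and to the summands of $XU_n$. Since $\Tr\rho$ is multiplicative, we obtain
\[
\Tr(\rho|\ker e_{XU_n})/\Tr(\rho|XT_n)\longrightarrow1.
\]
But $\rho$ is scalar on $T_n$, and every non-zero subrepresentation of $XT_n$ has dimension at least $\dim T_n/\dim X$. So the projection is onto for large $n$, as claimed.

Now let $X$ be irreducible. Choose $U\in\Rep\GG$ which has a $\KK$-subrepresentation in common with $X$. By the claim and Proposition \ref{highest}, $XU_n$ and $UU_n$ have a common summand in $\cE(\KK,V)$ for large $n$. Frobenius reciprocity embeds $X$ in $UU_n\overline{U_n}$. Hence $X\in\Rep\GG$, which proves (2).
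\end{proof}

We finish by returning to the invariants studied in \cite{KS}. Recall from \cite{Me} that the dual of $\GG$ is \emph{torsion free} if every finite dimensional ergodic $\GG$-$\mathrm{C}^*$-algebra has the form $\mathrm{B}(U)$.

\begin{corollary}
Let $\GG$ be a compact matrix quantum group of polynomial growth, or more generally with finite dimensional boundary. Assume that its dual is torsion free, or that $\Pol(\GG)$ is a domain, or that finite dimensional modules separate the points of $\Pol(\GG)$. Then $\Rep\GG=\cE(\KK,V)$, and $\mathfrak{g}=0$ exactly when $\GG$ is of Kac type.

For each irreducible $U$ let $m_U$ be the multiplicity of the largest eigenvalue of $\rho_U$. Then the eigenvalue list of $\rho_U$ consists of $m_U$ copies of the list of $\prod K_i^{n_i}$ on an irreducible $U_q(\mathfrak{g})$-module. In particular it is symmetric under inversion, $\dim U/m_U$ is the degree of an irreducible representation of $\mathfrak{g}$, and
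\[
\Tr\rho_U\leq m_U\|\rho_U\|\prod_{\beta>0}\bigl(1-\exp(-2(\delta,\beta))\bigr)^{-1}.
\]
\end{corollary}

\begin{proof}
If $\HH\neq\GG$, then $B_\HH$ contains a finite dimensional coideal $B\neq\CC$. This is an ergodic $\GG$-$\mathrm{C}^*$-algebra with a character, so it is not a full matrix algebra. It also contains a non-zero idempotent of $I$. That idempotent is a zero divisor, and by Lemma \ref{nilp} it acts as zero on every finite dimensional module. So each of the three assumptions gives $\HH=\GG$. The rest follows from Theorem \ref{main} and \eqref{ratio}.
\end{proof}

\end{document}
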